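\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\V}{{\mathcal V}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\perf}{{\mathrm{perf}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
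\newcommand{\RZ}{\operatorname{RZ}}
\newcommand{\isom}{\simeq}
\newcommand{\tensor}{\otimes}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Subrings of the Grothendieck ring]
{The Grothendieck ring of varieties contains every connected graded ring of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Subrings of the Grothendieck ring of varieties}
\label{statement}

Fix a field $k$, and write $\V_k$ for the category of geometrically
reduced separated $k$-schemes of finite type.
The ring $K_0(\V_k)$ has an additive generator $[X]$ for each
isomorphism class in $\V_k$, and a relation $[X]=[Y]+[X-Y]$ for each
closed immersion $Y\subset X$ in $\V_k$. Its multiplication comes from
the product over $k$.

Poonen~\cite{poonen} found zerodivisors in $K_0(\V_k)$ in
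characteristic zero, and conjectured that they exist in characteristic
$p$ as well. Further zerodivisors were found by
Koll\'ar~\cite{kollar-conics}, by Naumann~\cite{naumann} over finite
fields, and by Borisov~\cite{borisov}.
In characteristic zero, Ganz~\cite{ganz1,ganz2} recently showed that
the ring is not reduced, and Becerra and Lupercio~\cite{BL} constructed
a square-zero ideal with elements of every finite additive order.
(We know the preprints of Ganz only through~\cite{BL}.)
Over algebraically closed fields of characteristic $p=11$ or $p>13$,
zerodivisors and nilpotents were obtained in~\cite{joshi,bot} for a
variant of the ring defined by blow-up relations.

These results solve particular systems, such as $xy=0$ or $x^2=0$, in
nonzero elements of $K_0(\V_k)$. We treat all homogeneous systems over
all fields. A {\em monomial ring} is the quotient of
$\Z[x_1,\dots,x_s]$ by an ideal generated by nonconstant monomials.
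A {\em connected graded ring of finite rank} is a commutative ring
$R=\bigoplus_{i\ge0}R_i$ with $R_0=\Z$ whose additive group is free of
finite rank.

\begin{theorem}
\label{main}
Let $k$ be any field. Then $K_0(\V_k)$ contains a copy of
\begin{enumerate}
\item[(a)] every monomial ring;
\item[(b)] every connected graded ring of finite rank.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{systems}
Let $k$ be any field. Let $f_1,\dots,f_m\in\Z[x_1,\dots,x_s]$ be
homogeneous of positive degree for some positive integer weights, and
let $g_1,\dots,g_t\in\Z[x_1,\dots,x_s]$. The equations $f_i=0$ have a
solution in $K_0(\V_k)$ at which every $g_j$ has infinite additive
order if and only if no $g_j$ belongs to the ideal $(f_1,\dots,f_m)$ of
$\Q[x_1,\dots,x_s]$.
\end{corollary}

The ring $\Z[x,y]/(xy)$ gives Poonen's theorem and his conjecture.
The rings $\Z[x]/(x^n)$ give nilpotents of every index, over every
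field. The rings $\Z[x_1,\dots,x_s]/(x_ix_j:i\ne j)$ show that
$\Spec K_0(\V_k)$ always has infinitely many irreducible components.

\begin{rem}
Part (b) becomes false if torsion is allowed:
by Lemma~\ref{torsion}, the ring $\Z[x]/(2x,x^4)$ does not embed in
$K_0(\V_k)$ in characteristic zero. It also becomes false if the
grading is dropped, since the Euler characteristic
$K_0(\V_k)\to\Z$ rules out $\Z[\sqrt2]$. We do not know whether every
ring $\Z\oplus N$ embeds, where $N$ is an ungraded nilpotent ideal that
is free of finite rank.
\end{rem}

Sections~\ref{cyclic} and~\ref{quotients} construct varieties over the
prime field and determine the isomorphisms among their products.
Sections~\ref{presheaves} and~\ref{independence} show, without
resolution of singularities in characteristic $p$, that their classes
satisfy no other relations. This gives (a).
Sections~\ref{labelled} and~\ref{graded} are purely algebraic and can
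be read separately; they reduce (b) to (a).

\section{Abelian varieties with cyclic subgroups}
\label{cyclic}

Let $k_0$ be the prime field of $k$ and $\kbar$ an algebraic closure of
$k$. We identify a finite \'etale group scheme over $k_0$ with its
Galois module of $\kbar$-points. A homomorphism of abelian varieties
over $\kbar$ is called {\em bijective} if it is so on $\kbar$-points.

\begin{lemma}
\label{abelianvariety}
For each $r\ge1$ there are distinct primes
$\ell_0,\dots,\ell_r\equiv3\pmod4$, invertible in $k$, an abelian
variety $A$ over $k_0$, and a Galois-stable cyclic subgroup
$C\subset A(\kbar)$ of order $n=\ell_0\cdots\ell_r$, such that:
\begin{enumerate}
\item[(i)] the Galois group acts on $C$ through squares in $(\Z/n)^*$;
\item[(ii)] for all $N$, every bijective endomorphism of $A_\kbar^N$
preserves $C^N$, and its determinant on $C^N$ is $\pm1$ times a square
in $(\Z/n)^*$.
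\end{enumerate}
\end{lemma}

The determinant in (ii) is what will distinguish our varieties. We need
(ii) for all bijective endomorphisms, and not only for automorphisms,
because the invariant of Section~\ref{independence} does not see purely
inseparable maps.

\begin{proof}
Suppose first that $k_0=\Q$. Choose the primes arbitrarily, and
consider $f=x^n+t^2(x+1)^2$. The cover $s=x^n/(x+1)^2$ of the $s$-line
has three branch points. The monodromy is an $n$-cycle $\sigma$ at $0$,
has cycle type $(2,n-2)$ at $\infty$, and is a transposition at the
third point. The transposition therefore has the form $(i,\sigma^2i)$,
and since $n$ is odd, the monodromy group is $S_n$. The quadratic
subextension of the Galois closure ramifies at the third point, so it
differs from $\Qbar(\sqrt{-s})$. Hence $f$ has Galois group $S_n$ over
$\Q(t)$. By Hilbert irreducibility, fix $t\in\Q^*$ for which $f$ has
Galois group $S_n$ over $\Q$.

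Let $A$ be the Jacobian of $y^2=f(x)$. Zarhin's theorem~\cite{zarhin}
says that in characteristic zero, a polynomial of degree $n\ge5$ with
Galois group $S_n$ gives a Jacobian whose geometric endomorphism ring
is $\Z$. Let $P=(0,t)$. The function $y-t(x+1)$ has divisor
$nP-n\infty$, and all positive odd integers less than $n$ are
Weierstrass gaps at $\infty$. Thus $P-\infty$ is a rational point of
$A$ of order $n$. The subgroup that it generates satisfies (i) and
(ii).

Now let $k_0=\F_p$. Take for $A$ an elliptic curve whose Frobenius
$\pi$ has trace $1$; one exists by~\cite[Theorem~4.1]{waterhouse}.
It is ordinary, and $\OO=\End(A_\kbar)$ is an order in
$K=\Q(\sqrt{1-4p})$. Since $4p-1$ is not a square, $-1$ is not a square
in $K$. Neither is $\pm\pi$, which has norm $p$. By Chebotarev's
theorem, $K$ has infinitely many primes of degree one modulo which
$\pi$ is a square and $-1$ is not. Choose $r+1$ of them, with distinct
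residue characteristics $\ell_j$ prime to $p$ and to the conductor of
$\OO$. They define an invertible ideal $\mathfrak n$ of $\OO$ with
$\OO/\mathfrak n=\Z/n$. Then $C=A[\mathfrak n]$ is cyclic of order $n$
and satisfies (i).

A bijective $u\in M_N(\OO)$ has infinitesimal kernel, so it divides a
power of $\pi$. Hence $\det u$ divides a power of $\pi$, so it is a
purely inseparable endomorphism of $A$, and $\det u=\zeta\pi^b$ with
$\zeta\in\OO^*$. We have $\zeta^6=1$, so $\zeta=\pm\zeta^4$. This
proves (ii).
\end{proof}

Fix these data, and a prime $q\equiv1\pmod n$ invertible in $k$. Fix
also elliptic curves $E_1,E_2$ over $k_0$ that are not isogenous over
$\kbar$. (Over $\F_p$, take traces $0$ and $1$.) If $Y_\kbar$ is
isogenous to $E_1^a\times E_2^b$, let $H(Y)$ be the group of
$\kbar$-points common to its two isotypic components. This construction
respects products and bijective homomorphisms. By a {\em character} we
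mean a homomorphism to $\F_q^*$. The {\em square class} of a character
$\chi$ of $C$ is $\{\chi^{a^2}:a\in(\Z/n)^*\}$.

\begin{lemma}
\label{fibers}
To each nontrivial character $\chi$ of $C$ one can attach an abelian
variety $Y_\chi$ over $k_0$, with an action of $C/\ker\chi$ by group
automorphisms, depending only on the square class of $\chi$, such that:
\begin{enumerate}
\item[(i)] $C$ has finitely many fixed points on $Y_\chi$;
\item[(ii)] $H(Y_\chi)$ is defined, and as a $C$-module it is the sum
of the characters in the square class of $\chi$, each taken once;
\item[(iii)] for $b\in(\Z/n)^*$ there is a $k_0$-isomorphism
$\theta_b\colon Y_\chi\to Y_{\chi^b}$ with
$\theta_b\circ(bc)=c\circ\theta_b$ for all $c\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite extension $k_1$ of $k_0$ over which both $E_i$ have a
point of order $q$. The Weil restriction $B_i$ of $(E_i)_{k_1}$ to
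$k_0$ contains the constant group $\F_q$. Put $D=C/\ker\chi$. Let $Y_i$
be the abelian variety over $k_0$ of maps $D\to B_i$ whose values have
sum zero, with $D$ acting by translation of the argument.
The characters in the square class of $\chi$ are points of both $Y_1$
and $Y_2$. Their $\F_q$-span $H$ is Galois-stable by
Lemma~\ref{abelianvariety}(i). Put $Y_\chi=(Y_1\times Y_2)/H$, with $H$
embedded diagonally. Its isotypic components are the images of $Y_1$
and $Y_2$, which meet in a copy of $H$. This gives (ii).
The fixed points on $Y_i$ are constant maps with value killed by $|D|$,
which gives (i). For (iii), precompose maps with multiplication by $b$.
\end{proof}

\section{Quotients of abelian varieties and their products}
\label{quotients}

Let $\Sigma$ be the quotient of $(\Z/n)^*$ by its squares. Let
$w\in\Sigma$ be the class that is $-1$ modulo $\ell_0$ and $1$ modulo
$n/\ell_0$. Fix a faithful character $\chi$ of $C$, and write
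$\chi=\chi_1\chi_2$ with $\chi_1$ of order $\ell_0$ and $\chi_2$ of
order $n/\ell_0$. For $m\ge1$ and $a\in\Sigma$, define
\[
 T_m(a)=(A\times Y_{\chi^a}^m)/C,\qquad
 S_m(a)=(A\times Y_{\chi_1^a}^m\times Y_{\chi_2^a}^m)/C,
\]
where $C$ acts diagonally, and by translation on $A$. The actions are
free, so these are smooth, projective, geometrically connected
varieties over $k_0$.

Consider a product $X=X_1(a_1)\times\dots\times X_N(a_N)$ in which each
$X_i$ is one of the symbols $T_m$ or $S_m$. Its {\em shape} is the
multiset $\sigma$ of these symbols, and its {\em twist} is
$a_1\cdots a_N$. Let $\Sigma_\sigma$ be the subgroup
$\langle-1,w\rangle$ if some symbol $S_m$ is repeated in $\sigma$, and
$\langle-1\rangle$ otherwise.

\begin{lemma}
\label{products}
Let $X$ and $X'$ be such products, with shapes $\sigma,\sigma'$ and
twists $a,a'$. The following are equivalent:
\begin{enumerate}
\item $X\isom X'$ over $k_0$;
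\item there is a universal homeomorphism $X_\kbar\to X'_\kbar$ over
$\kbar$;
\item $\sigma=\sigma'$ and $a'/a\in\Sigma_\sigma$.
\end{enumerate}
\end{lemma}

The isomorphisms come from lifting matrices from $\SL_N(\Z/n)$ to
$\SL_N(\Z)$, as in the counterexamples to cancellation of
Charlap~\cite{charlap} and Fujita~\cite{fujita}. Nilpotents arise
because in $S_m\times S_m$ one can interchange half of each fiber,
which changes the twist by $w$. For example, $X=S_1(1)$ and $X'=S_1(w)$
are not isomorphic, but $X\times X\isom X\times X'\isom X'\times X'$.

\begin{proof}
Write $X=(A^N\times Y)/C^N$ and $X'=(A^{N'}\times Y')/C^{N'}$.
Clearly (1) implies (2).

Assume (3), and order the factors so that their symbols agree.
If $u\in\GL_N(\Z)$, and $\theta\colon Y\to Y'$ is an isomorphism with
$\theta\circ c=u(c)\circ\theta$ for $c\in C^N$, then $u\times\theta$
induces $X\isom X'$. If $a'=\pm a$, choose representatives
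$b_i\in(\Z/n)^*$ of $a_i'/a_i$ whose product is $\pm1$. Take
$\theta=\prod\theta_{b_i}$, and let $u$ lift the diagonal matrix with
entries $b_i^{-1}$. It remains to change the twist of
$S_m(a_1)\times S_m(a_2)$ by $w$. Take $u\in\SL_2(\Z)$ congruent to
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo
$\ell_0$ and to the identity modulo $n/\ell_0$. Let $\theta$
interchange the two factors belonging to $\chi_1$, applying
$\theta_{-1}$ to the one moved into first place. We obtain an
isomorphism to $S_m(a_1')\times S_m(a_2')$, where $(a_1',a_2')$ is
$(-a_2,a_1)$ modulo $\ell_0$ and $(a_1,a_2)$ modulo $n/\ell_0$.
This proves (1).

Assume (2), and work over $\kbar$. The group $C^N$ acts faithfully on
$Y$, hence on its Tate modules. So $\pi_1(A^N\times Y)$ consists exactly
of the elements of $\pi_1(X)$ with open centralizer. A universal
homeomorphism induces an isomorphism of fundamental groups. Ours
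therefore lifts to a universal homeomorphism
$A^N\times Y\to A^{N'}\times Y'$, equivariant for some isomorphism
$\gamma\colon C^N\to C^{N'}$. In particular $N=N'$. The lift is a
bijective homomorphism $h$ followed by a translation, and $h$ is
$\gamma$-equivariant for the linear parts of the actions. By
Lemma~\ref{fibers}(i), $h=u\times\theta$ with $u\in\End(A^N)$ and
$\theta\colon Y\to Y'$. Comparing translations on $A^N$ gives
$\gamma=u|_{C^N}$. Thus $\det\gamma=\pm1$ in $\Sigma$, by
Lemma~\ref{abelianvariety}(ii).

The map $\theta$ induces a $\gamma$-equivariant isomorphism
$H(Y)\to H(Y')$. So composition with $\gamma$ matches the characters of
$C^N$ in $H(Y')$ with those in $H(Y)$, preserving orders and
multiplicities. Every such character factors through one projection
$C^N\to C$. The characters of order $n$ give a bijection between the
$T$-factors of $X'$ and of $X$, preserving the subscripts $m$. The
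characters of order $\ell_0$ give such a bijection between the
$S$-factors, and those of order $n/\ell_0$ give another. Hence
$\sigma=\sigma'$. Moreover $\gamma$ is a monomial matrix modulo
$\ell_0$ and modulo $n/\ell_0$, and the entry matching the factor $i$
of $X'$ with the factor $j$ of $X$ is $a_j/a_i'$ times a square. So
$\det\gamma$ is $a/a'$ times a sign modulo $\ell_0$ and a sign modulo
$n/\ell_0$. If no $S_m$ is repeated, the two bijections between
$S$-factors coincide, and the two signs agree. In either case (3)
follows.
\end{proof}

\section{Birational presheaves in characteristic $p$}
\label{presheaves}

In this section and the next, $k$ is algebraically closed, and schemes
are separated and of finite type over $k$ unless constructed as limits.
Let $\cB$ be the localization of the category of smooth connected
schemes at the dominant morphisms whose reduced geometric generic fiber
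is a point or an irreducible rational curve. This is a variant of the
birational category of Kahn and Sujatha~\cite{KS}. Let $\cA$ be the
category of presheaves of abelian groups on $\cB$.

For the rest of this section $k$ has characteristic $p>0$. We extend
each $F\in\cA$ to a cohomology theory on all schemes, and show that its
values on smooth schemes do not change.

The letter $V$ always denotes a perfect valuation ring containing $k$,
possibly a field. For an integral scheme $T$, a {\em model} of $T$ is an
integral scheme $T'$, proper and dominant over $T$, with
$k(T')\subset k(T)^\perf$. The limit of the models is the quasi-compact
space $\RZ(T)$ of valuation rings of $k(T)^\perf$ with a center on $T$.
A {\em chart} for $V\in\RZ(T)$ is a smooth open neighborhood of the
center of $V$ on a model. Temkin's inseparable local
uniformization~\cite[Theorem~1.3.2]{temkin} says that charts exist, and
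hence that they are cofinal among all factorizations
$\Spec V\to T'\to T$.

Declare a family $\{X_i\to X\}$ to be a cover if every $k$-morphism
$\Spec V\to X$ lifts to some $X_i$. This is a perfect version of the
rh-topology of~\cite{GL}. For a presheaf $G$, let $G(V)$ be the colimit
of $G(T)$ over the maps $\Spec V\to T$. These stalks are unchanged by
sheafification, and they detect exactness of sequences of sheaves.

\begin{lemma}
\label{smoothcover}
Every scheme $X$ has a finite cover by smooth connected schemes.
\end{lemma}

\begin{proof}
We may assume that $X$ is affine and integral, and that the lemma holds
in smaller dimension. Put $K=k(X)^\perf$. By Temkin's theorem and
quasi-compactness, there are finitely many smooth $k$-algebras
$\OO(X)\subset R_i\subset K$ such that every member of $\RZ(X)$
contains one of them. Choose a dense affine open $X^\circ$ with all
$R_i\subset\OO(X^\circ)^\perf$. It suffices to lift the maps
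$\Spec V\to X$ that take the generic point into $X^\circ$. Extend
$\OO(X^\circ)^\perf\to\Frac V$ to a place of $K$ with values in an
algebraic closure of $\Frac V$, and extend $V$ to a valuation ring of
that closure. Its inverse image in $K$ belongs to $\RZ(X)$, so contains
some $R_i$. This $R_i$ maps into $V$.
\end{proof}

A {\em blow-up square} consists of a proper map $X'\to X$, a closed
subscheme $Z\subset X$ outside which the map is a universal
homeomorphism, and the inverse image $E$ of $Z$. Let $\Z(X)$ be the
sheaf freely generated by $X$. By the valuative criterion,
$X'(V)-E(V)\to X(V)-Z(V)$ is bijective, so
\begin{equation}
\label{square}
 0\to\Z(E)\to\Z(X')\oplus\Z(Z)\to\Z(X)\to0
\end{equation}
is exact. There is a similar sequence for a union of two open subsets.

Fix $F\in\cA$. Let $\widetilde F$ be the sheaf associated with
$X\mapsto\varinjlim_{X\to U}F(U)$, where $U$ is smooth and connected.
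By Temkin's theorem, $\widetilde F(V)$ is the filtered colimit of $F(U)$
over dominant maps $\Spec V\to U$. It follows that
$F\mapsto\widetilde F$ is exact, and that
\begin{equation}
\label{stalks}
 \widetilde F(V)=\widetilde F(\Frac V),\qquad
 \widetilde F(k(U)^\perf)=F(U).
\end{equation}
Let $\cF$ be an injective resolution of $\widetilde F$. The complex
$\cF(X)$ computes $H^*(X,\widetilde F)$, and $\cF(V)$ is a resolution
of $\widetilde F(V)$.

By a {\em theory} over a scheme $S$ we mean a presheaf $\cG$ of
complexes on $S$-schemes, in degrees $\ge-1$, which vanishes on the
empty scheme, and which turns blow-up squares and unions of two open
subsets into short exact sequences. Its stalk at $\Spec V\to S$ is
defined as above. For an $S$-scheme $X$, the presheaf
$T\mapsto\cF(X\times_ST)$ is a theory. So are cones of maps between
theories of this form, and filtered colimits of such cones.

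\begin{lemma}
\label{localglobal}
Let $\cG$ be a theory over an integral scheme $T$, with $\cG(V)$ acyclic
for all $V\in\RZ(T)$. Then the colimit of $\cG(T')$ over the models $T'$
of $T$ is acyclic. If also $\cG$ is acyclic on all $T$-schemes of
dimension less than $\dim T$, then $\cG(T)$ is acyclic.
\end{lemma}

\begin{proof}
A quasi-compact open subset of $\RZ(T)$ comes from an open subset of
every sufficiently fine model. Taking colimits of $H^q\cG$ gives
presheaves $h^q$ on these subsets, with Mayer--Vietoris sequences and
zero stalks. If $h^{q-1}=0$, a section of $h^q$ that vanishes locally
is zero, so $h^q=0$. This proves the first assertion. Under the
additional hypothesis, blow-up squares show that each
$\cG(T)\to\cG(T')$ is a quasi-isomorphism.
\end{proof}

In inductions on dimension we pass from integral schemes to arbitrary
ones by the blow-up square given by the disjoint union of the reduced
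components. Now apply the lemma to the cone of
$\cF(T')\to\varinjlim_U\cF(T'\times_TU)$, where $U$ runs over the dense
open subsets of $T$. By~\eqref{stalks} we obtain a quasi-isomorphism
\begin{equation}
\label{generic}
 \varinjlim_{\text{models }T'}\cF(T')\isom\widetilde F(k(T)^\perf).
\end{equation}

Fix a prime $\ell\ne p$. A {\em tree} is a connected proper scheme of
dimension at most $1$ over an algebraically closed field, with
$H^1(-,\Z_\ell)=0$. A tree of dimension $1$ has rational unibranch
components, and the incidence graph of its components and their
intersection points is a tree. Connected closed subschemes of trees are
trees. A {\em tree map} is a proper morphism whose geometric fibers are
trees.

\begin{lemma}
\label{aretrees}
Let $E\to Z$ be a proper surjection of normal integral schemes, with
fibers of dimension at most $1$. It is a tree map if either
\begin{enumerate}
\item[(i)] its geometric generic fiber is an irreducible tree of
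dimension $1$, or
\item[(ii)] $Z$ is smooth and $E$ is a model of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The geometric fibers are connected by Zariski's connectedness theorem.
Replace $Z$ by a strict henselization. Then $E$ is still normal and
integral. By proper base change, we must show that every continuous
homomorphism $\alpha\colon\pi_1(E)\to\Z_\ell$ is zero.

In case (i), the fundamental group of the generic fiber surjects onto
$\pi_1(E)$, and on that fiber $\alpha$ comes from a character $\beta$ of
the absolute Galois group of the function field of $Z$. Take a closed
point $x$ of the closed fiber, and $g\in\OO_{E,x}$ whose restriction to
that fiber has an isolated zero at $x$. Then $\Spec\OO_{E,x}/(g)$ is
finite over $Z$, and it dominates $Z$ because it has the same dimension.
It is strictly henselian, so $\alpha$ vanishes on it. Hence $\beta$
vanishes on an open subgroup, and $\beta=0$.

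In case (ii), the map is a universal homeomorphism over an open subset
$Z^\circ$ whose complement has codimension at least $2$. By
Zariski--Nagata purity, $\pi_1(Z^\circ)$ is trivial. It surjects onto
$\pi_1(E)$, since $E$ is normal.
\end{proof}

We will use the flattening theorem~\cite[5.2.2]{RG} in the following
form. Let $T$ be a chart for $V$, and let $E'\to T$ be dominant with
$E'$ integral and generic fiber of dimension $e$. Then over all
sufficiently fine charts, the strict transform of $E'$ has fibers of
dimension at most $e$.

\begin{lemma}
\label{treemaps}
If $E\to Z$ is a tree map, then $\cF(Z)\to\cF(E)$ is a
quasi-isomorphism.
\end{lemma}

\begin{proof}
We use induction on $\dim Z$, and then, for integral $Z$, on the number
$c$ of one-dimensional components of the geometric generic fiber.
Fix $V\in\RZ(Z)$. By Lemma~\ref{localglobal}, it suffices to show that
$\cF(T)\to\cF(E_T)$ becomes a quasi-isomorphism in the colimit over the
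charts $T$ for $V$. The induction on dimension and~\eqref{square} give
the following principle.
\begin{quote}
$(*)$ A morphism between two tree maps over $T$ that is a universal
homeomorphism on generic fibers induces a quasi-isomorphism on $\cF$.
\end{quote}
This settles the case $c=0$.

Let $c=1$. Let $L$ be the perfection of the function field of the
component of $E$ that dominates $Z$. Consider the pairs $(T,E')$ in
which $T$ is a chart and $E'$ is a model of the dominating component of
$E_T$. By flattening, the pairs with $E'$ normal and with fibers of
dimension at most $1$ over $T$ are cofinal. For them,
$\cF(E_T)\isom\cF(E')$ by Lemma~\ref{aretrees}(i) and $(*)$. Thus
$\varinjlim_T\cF(E_T)\isom\widetilde F(L)$ by~\eqref{generic}. Finally,
$\widetilde F(V)\to\widetilde F(L)$ is an isomorphism, by~\eqref{stalks}
and the definition of $\cB$.

Let $c\ge2$. Call a component of the geometric generic fiber a
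{\em leaf} if it meets the union of the others in just one point, its
attaching point. Let $\Gamma_1$ be the union of the attaching points and
the components that are not leaves; this is a smaller tree, possibly a
point. Let $\Gamma_2$ be the disjoint union of the normalized leaves,
and $P$ the set of leaves. The attaching points give a section of
$\Gamma_2\to P$. These data descend to $k(Z)^\perf$, and hence to $k(T)$
for a sufficiently fine chart $T$.

Let $E_1$ be the closure of $\Gamma_1$ in $E_T$. Let $T_2$ be the
normalization of $T$ in $P$, and $E_2$ the normalization of $E_T$ in
$\Gamma_2$. Then $E_1\to T$ is a tree map by the connectedness theorem,
and $E_2\to T_2$ is a tree map by Lemma~\ref{aretrees}(i). By
flattening we may assume that the closure in $E_T$ of the attaching
points is finite over $T$. Since $T_2$ is normal, the section then
extends to a section $T_2\to E_2$, whose image in $E_T$ lies in $E_1$.
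Form the pushout $E_3=E_1\amalg_{T_2}E_2$, as the spectrum of a fiber
product of finite $\OO_{E_T}$-algebras. A geometric fiber of $E_3\to T$
is a tree with further trees attached at one point each, so it is a
tree. Consider
\[
 \cF(T)\to\cF(E_T)\to\cF(E_3)\to\cF(E_1).
\]
The second map is a quasi-isomorphism by $(*)$. So is the third, because
the pushout is a blow-up square and $\cF(E_2)\isom\cF(T_2)$ by the case
$c=1$. So is the composite, by induction on $c$. Hence so is the first.
\end{proof}

\begin{lemma}
\label{acyclic}
\begin{enumerate}
\item[(i)] If $X$ is smooth and connected, then $F(X)\to\cF(X)$ is a
quasi-isomorphism.
\item[(ii)] For any $X$, we have $H^q(X,\widetilde F)=0$ for $q>\dim X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{stalks} and invariance under universal homeomorphisms, it
suffices to prove $\cF(X)\isom\cF(U)$ for every dense open
$U\subset X$. This is local on $X$, and trivial if $\dim X=0$. By
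Quillen's presentation lemma~\cite[\S7, Lemma~5.12]{quillen}, we may
assume that there is a smooth morphism $X\to S=\Aff^{\dim X-1}$ that is
quasi-finite on $X-U$. By Lemma~\ref{localglobal} and induction on
dimension, it is enough to show that the theory
$T\mapsto\operatorname{cone}(\cF(X_T)\to\cF(U_T))$ has acyclic stalk at
each $V\in\RZ(Z)$, for each integral $S$-scheme $Z$.

Let $T$ be a chart for $V$. Then $X_T$ is smooth over $k$. Choose a
model of each of its components. After refining $T$ and the models, we
may assume that these are normal with fibers of dimension at most $1$
over $T$. By Lemmas~\ref{aretrees}(ii) and~\ref{treemaps}, passing to
these models does not change $\cF$. So by~\eqref{generic},
$\varinjlim_T\cF(X_T)$ is quasi-isomorphic to $\prod_L\widetilde F(L)$,
where $L$ runs over the perfections of the function fields of the
components of $X_{\Frac V}$. The same computation applies to $U$, and
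the fields $L$ are the same, since $U$ is dense in every fiber.

(ii) We use induction on $\dim X$, and may assume that $X$ is integral.
By~\eqref{generic}, a class of degree $q>\dim X$ vanishes on some model
$X'$. Complete $X'\to X$ to a blow-up square with $Z$ and $E$ of smaller
dimension. The class vanishes on $Z$, so it comes from
$H^{q-1}(E,\widetilde F)=0$.
\end{proof}

\section{Classes of varieties without rational curves}
\label{independence}

We say that $X$ has {\em no rational curves} if it receives no
nonconstant map from $\PP^1$ over any extension of $k$. In
characteristic zero, put $X^\perf=X$.

\begin{lemma}
\label{independent}
Let $k$ be algebraically closed. Let $X_1,\dots,X_s$ be smooth connected
projective varieties with no rational curves, such that the $k$-schemes
$X_i^\perf$ are pairwise nonisomorphic. Then the classes $[X_i]$ are
$\Z$-linearly independent in $K_0(\V_k)$.
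\end{lemma}

\begin{proof}
First we show that the $X_i$ are pairwise nonisomorphic in $\cB$.
By Abhyankar's lemma~\cite[VI.1.9]{kollar-book}, a rational map from a
smooth variety to a proper variety with no rational curves is a
morphism. Hence $\Mor_k(U^\perf,X_i^\perf)=X_i(k(U)^\perf)$ for smooth
connected $U$. As a functor of $U$, this inverts the morphisms used to
define $\cB$, because a purely inseparable cover of a rational curve
over an algebraically closed field is rational. An isomorphism
$X_i\isom X_j$ in $\cB$ thus gives bijections
$\Mor_k(X_i^\perf,X_t^\perf)\isom\Mor_k(X_j^\perf,X_t^\perf)$ natural in
$X_t^\perf$. Yoneda's lemma forces $i=j$.

In particular no two of the $X_i$ are stably birational. In
characteristic zero, the lemma now follows from the theorem of Larsen
and Lunts~\cite{LL,bittner}, which provides a homomorphism from
$K_0(\V_k)$ to the free abelian group on stable birational classes
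sending each smooth connected projective variety to its class.

In characteristic $p$ we construct a substitute, modelled on the weight
complexes of Gillet and Soul\'e~\cite{GS}. For smooth connected $U$, let
$P_U=\Z[\Mor_\cB(-,U)]$, a projective object of $\cA$, and extend this
notation additively to disjoint unions. There are natural maps
$\Z(U)\to\widetilde P_U$. By Lemma~\ref{smoothcover}, any scheme $X$ has
a hypercover $U_\bullet$ by smooth schemes of finite type. The complex
$\Z(U_\bullet)$ resolves $\Z(X)$. So we obtain a morphism
$\Z(X)\to\widetilde P(X)$ in the derived category of sheaves, where
$P(X)=P_{U_\bullet}$. By Lemma~\ref{acyclic}(i), it induces isomorphisms
of Hom groups in the derived categories,
\begin{equation}
\label{corepresent}
 \Hom(P(X),F)\isom\Hom(\Z(X),\widetilde F),
\end{equation}
for every shift $F$ of an object of $\cA$, and hence for every bounded
complex $F$. By Lemma~\ref{acyclic}(ii), $\Hom(P(X),F[q])=0$ for all
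$F\in\cA$ and $q>e=\dim X$. Therefore $P(X)$ is exact in homological
degrees greater than $e$, and the cokernel of $P_{U_{e+1}}\to P_{U_e}$
is projective. We replace $P(X)$ by its truncation, a bounded complex of
finitely generated projectives. It is determined up to homotopy
equivalence by~\eqref{corepresent}. Let $\epsilon(X)$ be its Euler
characteristic in the Grothendieck group $G$ of finitely generated
projectives in $\cA$.

For a blow-up square, \eqref{corepresent} gives a map
$P(E)\to P(X')\oplus P(Z)$. By~\eqref{square} and the five lemma, its
cone satisfies~\eqref{corepresent} for $X$. Hence
\[
 \epsilon(X)-\epsilon(Z)=\epsilon(X')-\epsilon(E).
\]
Given $X$, choose a proper scheme $\overline X$ containing it as an open
subscheme, and put
$\mu(X)=\epsilon(\overline X)-\epsilon(\overline X-X)$. Two choices are
compared through the closure of $X$ in their product, and the last
formula shows that they give the same value. If $Y\subset X$ is closed,
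we may compute $\mu(X-Y)$ with $\overline X$ and $\mu(Y)$ with
$Y\cup(\overline X-X)$. This gives $\mu(X)=\mu(Y)+\mu(X-Y)$. So $\mu$
is an additive map $K_0(\V_k)\to G$, with $\mu(X_i)=[P_{X_i}]$.

It remains to show that the $[P_{X_i}]$ are independent in $G$.
On the set of all endomorphisms in $\cB$, let $\sim$ be the equivalence
relation generated by $\alpha\beta\sim\beta\alpha$. The
Hattori--Stallings trace, which sums the diagonal entries of an
idempotent matrix, maps $G$ to the free abelian group on the
equivalence classes. It sends $[P_U]$ to the class of $\mathrm{id}_U$.
If $\phi\sim\psi$ by a chain of $m$ elementary steps, then composing
along the chain gives $\alpha,\beta$ with $\beta\alpha=\phi^m$ and
$\alpha\beta=\psi^m$. So $\mathrm{id}_U\sim\mathrm{id}_{U'}$ only if
$U\isom U'$ in $\cB$, and the lemma follows.
\end{proof}

\section{Labelled finite sets}
\label{labelled}

To map a graded ring to a monomial ring, we will send each generator to
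a long linear combination of monomials, in such a way that the terms
arising from each defining relation cancel in groups. The groupings for
relations that involve disjoint factors of a product have to be
compatible. This section shows that compatible groupings exist.
The problem resembles Gaifullin's construction of manifolds with
prescribed links~\cite{gaifullin}, though we solve it by homological
algebra.

Fix $d\ge1$, and put $[d]=\{1,\dots,d\}$. Fix a finite set $B$ with an
involution $x\mapsto-x$. A {\em relation} is a pair $(K,f)$, where
$K\subset[d]$ is nonempty and $f\colon B^K\to\Q$ is odd in each
variable. An {\em alphabet} is a finite set $\cS$ of letters, in which
each letter $a$ is assigned a relation $(K_a,f_a)$, its {\em type}. We
call $K_a$ the {\em support} of $a$. We write $\cS+b$ and $\cS-a$ for
the result of adding or removing a letter, and $\cS_I$ for the set of
letters with support in $I\subset[d]$. Let $\Gamma(\cS)$ be the group
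generated by $\cS$, subject only to the condition that letters with
disjoint supports commute.

A {\em configuration} for $(I,\cS)$ is a finite right
$\Gamma(\cS_I)$-set $\Omega$ with a labelling
$c=(c_i)\colon\Omega\to B^I$, such that for each $a\in\cS_I$:
\begin{enumerate}
\item[(C1)] $c_i(\omega a)=c_i(\omega)$ for $i\notin K_a$;
\item[(C2)] the sum of $f_a(c(\omega))$ over each cycle of $a$ is zero.
\end{enumerate}
Negating one coordinate $c_i$ throughout gives another configuration.

\begin{lemma}
\label{configurations}
Let $\cT$ be a finite set of relations, regarded also as an alphabet.
Let $\mu\in\Q[B^d]$ have zero contraction with $f$ in the coordinates
$K$, for every $(K,f)\in\cT$. Then $\mu$ is a rational linear
combination of elements $\sum_{\omega\in\Omega}[c(\omega)]$ with
$\Omega$ a configuration for $([d],\cT)$.
\end{lemma}

We would like to construct the action one letter at a time. But each
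new letter must commute with some of the old ones, so we must control
the orbits of the old letters and not merely the labels. The following
spaces record this information.

The {\em pattern} of $\omega\in\Omega$ is the function
$\gamma\mapsto c(\omega\gamma)$ on $\Gamma(\cS_I)$. Let $[\Omega]$ be
the formal sum of the patterns of all points of $\Omega$, and let
$M_I(\cS)$ be the $\Q$-span of these sums. A type-preserving map of
alphabets $\cS'\to\cS$ induces a map $M_I(\cS)\to M_I(\cS')$, which for
an inclusion we call restriction. For $\cR\subset\cS$, an element is
{\em $\cR$-null} if its restriction to $\cS-a$ is zero for every
$a\in\cR$.

For $J\subset I$, condition (C1) gives
\begin{equation}
\label{tensor}
 M_I(\cS_J)=\Q[B^{I-J}]\tensor M_J(\cS).
\end{equation}
So a function $g\colon B^{I-J}\to\Q$ gives an operator
$g\colon M_I(\cS)\to M_J(\cS)$, by restriction followed by contraction.
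By a {\em module} we mean any family of $\Q$-vector spaces
$(N_I)_{I\subset[d]}$ with such operators, which are linear in $g$,
compose by multiplication of functions, and are scalars when $I=J$.
Thus $M(\cS)$ is a module, functorially in $\cS$.

A {\em $\cT$-module} is a module on which each relation in $\cT$ acts as
zero. For any module $N$, the elements killed by all relations in $\cT$
form a $\cT$-module $N^\cT$. The $\cT$-modules are the modules over a
finite-dimensional $\Q$-algebra. Its indecomposable projectives $P^I$
are freely generated by one element in degree $I$. We have $P^I_I=\Q$,
and the radical of $P^I$ is concentrated in degrees $J\subsetneq I$.
Hence the algebra has global dimension at most $d$.

Note that $M(\cS)$ is killed by the type of every $a\in\cS$. Indeed, the
pattern of a point for $(I-K_a,\cS)$ is constant along each cycle of
$a$, so (C2) applies. The next lemma is a converse.

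\begin{lemma}
\label{oneletter}
Let $b\notin\cS$ be a letter of type $(K,f)$ with $K\subset I$, and let
$\cR\subset\cS$ consist of letters of this same type. If
$\mu\in M_I(\cS)$ is $\cR$-null and $f\mu=0$, then $\mu$ is the
restriction of an $\cR$-null element of $M_I(\cS+b)$.
\end{lemma}

\begin{proof}
After scaling, $\mu=[\Omega^+]-[\Omega^-]$. Both actions factor through
a finite quotient $G$ of $\Gamma(\cS_I)$. Replacing $\Omega^\pm$ by
$\Omega^\pm\times G$ and scaling again, we may assume that $G$ acts
freely. For a subgroup $G'\subset G$, a labelled free $G'$-orbit is
determined by the pattern of any one of its points. So a labelled free
$G'$-set is determined up to isomorphism by its sum of patterns. Hence
$\Omega^+$ and $\Omega^-$ become isomorphic on forgetting any one letter
of $\cR$. Now add to both a copy of $\Omega^-$ with one coordinate in
$K$ negated. This preserves the above properties, and makes
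$f[\Omega^+]=f[\Omega^-]=0$.

We claim that $\Omega=\Omega^\pm$ admits an action of $b$ making it a
configuration for $(I,\cS+b)$. Let $G'$ be the image of
$\Gamma(\cS_{I-K})$ in $G$. The function $f\circ c$ is constant on each
$G'$-orbit. Sort the orbits by their isomorphism classes as $G'$-sets
labelled by $B^{I-K}$. The equation $f[\Omega]=0$ says that the values
of $f\circ c$ on the orbits in each class have sum zero. Identify the
orbits in a class with one another, and let $b$ permute them cyclically.
Then $b$ commutes with $G'$ and satisfies (C1) and (C2).

Let $\nu^\pm\in M_I(\cS+b)$ be the average of the classes of
$\Omega^\pm$ over all admissible actions of $b$. The conditions for
admissibility do not involve the letters of $\cR$, since their support
meets $K$. So $\nu^+$ and $\nu^-$ have the same restriction to
$\cS+b-a$ for each $a\in\cR$, and $\nu^+-\nu^-$ is the desired element.
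\end{proof}

\begin{lemma}
\label{lifting}
Let $\cT$ be a finite set of relations, and consider alphabets with
types in $\cT$.
\begin{enumerate}
\item[(i)] For all $I$ and all $\cR\subset\cS$, every $\cR$-null element
of $M_I^\cT(\cS)$ lifts to an $\cR$-null element of $M_I^\cT(\cS+b)$.
\item[(ii)] $M^\cT(\cS)$ is an injective $\cT$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|\cT|$.

{\em Step 1: (i) holds if all letters of $\cR$ have the type of $b$.}
Let $\cS_0=\cS-\cR$, and let $\cT'$ be the set of types in $\cS_0+b$.
Take new letters $b_1,b_2,\dots$ of the type of $b$. Let $Z_s$ and $N_s$
be the modules of $\{b_1,\dots,b_s\}$-null elements in
\[
 M^{\cT'}(\cS_0+b_1+\dots+b_s)
 \quad\text{and}\quad
 M^{\cT'}(\cS_0+b_1+\dots+b_{s+1})
\]
respectively. Lemma~\ref{oneletter} gives exact sequences
\begin{equation}
\label{moore}
 0\to Z_{s+1}\to N_s\to Z_s\to0\qquad(s\ge0);
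\end{equation}
exactness is trivial in degrees $I$ not containing $K_b$. We must show
that $N_s^\cT\to Z_s^\cT$ is surjective. If $\cT'=\cT$, we are done.
Otherwise (ii) holds for $\cT'$. Let $\pi_j$ be the operator induced by
the map of alphabets that sends $b_j$ to $b_{s+1}$ and fixes the other
letters. The $\pi_j$, for $j\le s$, are commuting idempotents with
common kernel $N_s$. So $N_s$ is a direct summand of an injective
$\cT'$-module, and is injective. In the category of $\cT'$-modules we
get $\Ext^1(-,Z_s)=\Ext^{d+1}(-,Z_{s+d})=0$. Thus every $Z_s$ is
injective, and~\eqref{moore} splits. It therefore stays exact under
$N\mapsto N^\cT$.

{\em Step 2: (i) holds in general.}
We argue for all $\cS$ and $b$ at once, by induction on $|\cR|$, and then
on the number of letters in $\cR$ whose type differs from that of $b$.
Let $a$ be such a letter, and put $\cR'=\cR-a$. Let $\mu$ be
$\cR$-null. By induction it has an $\cR'$-null lift $\nu$ to $\cS+b$.
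The restriction $\delta$ of $\nu$ to $\cS-a+b$ is $(\cR'+b)$-null.
Let $b'$ be a new letter of the type of $b$. By the second induction,
$\delta$ has an $(\cR'+b)$-null lift to $\cS-a+b+b'$. By the first
induction, this has an $\cR'$-null lift $\xi$ to $\cS+b+b'$.
Let $\xi_1$ be the restriction of $\xi$ to $\cS+b$, and let $\xi_2$ be
its restriction to $\cS+b'$, with $b'$ renamed $b$. These agree on
$\cS$, and on $\cS-a+b$ they restrict to $\delta$ and $0$ respectively.
Hence $\nu-\xi_1+\xi_2$ is an $\cR$-null lift of $\mu$.

{\em Step 3: gluing.}
Let $\cD$ be a family of subsets of $\cS$, closed under taking subsets.
We claim that elements of $M_I^\cT(\cS')$ given for all $\cS'\in\cD$,
and compatible with restriction, come from one element of
$M_I^\cT(\cS)$. It suffices to extend the family to a minimal
$\cS'=\{a_1,\dots,a_s\}$ outside $\cD$. Suppose that an element of
$M_I^\cT(\cS')$ has the correct restriction to $\cS'-a_j$ for $j<t$.
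Its error on $\cS'-a_t$ is $\{a_1,\dots,a_{t-1}\}$-null, so by (i) we can
correct it without disturbing the earlier restrictions. This proves the
claim.

{\em Step 4: (ii) holds.}
It suffices to extend each homomorphism $\phi$ from the radical of $P^I$
to $M^\cT(\cS)$ over all of $P^I$. For $J\subsetneq I$, the map $\phi$
assigns an element of $M_J(\cS)$ to each function on $B^{I-J}$.
By~\eqref{tensor}, this amounts to an element $\mu_J\in M_I(\cS_J)$.
Since $\phi$ is a homomorphism, $\mu_J$ restricts to $\mu_{J'}$ for
$J'\subset J$. Let $(K,f)\in\cT$ with $K\subset I$. The contraction of
$f\mu_J$ with any function $g$ on $B^{I-(K\cup J)}$ is $\phi(fg)=0$, so
$\mu_J\in M_I^\cT(\cS_J)$. Since
$\cS_J\cap\cS_{J'}=\cS_{J\cap J'}$, Step~3 gives
$\mu\in M_I^\cT(\cS)$ restricting to all the $\mu_J$. Sending the
generator of $P^I$ to $\mu$ extends $\phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{configurations}]
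We have $\mu\in M_{[d]}^\cT(\emptyset)$. Apply Lemma~\ref{lifting}(i)
repeatedly, with $\cR$ empty, to lift it to $M_{[d]}(\cT)$.
\end{proof}

\section{Graded rings and monomial rings}
\label{graded}

\begin{lemma}
\label{embedding}
Every connected graded ring of finite rank embeds in a monomial ring.
\end{lemma}

\begin{rem}
A related question is Watanabe's conjecture that graded Artinian complete
intersections embed in quadratic ones; see~\cite{mcdaniel}. That
conjecture asks for embeddings preserving the standard gradings, which
ours do not.
\end{rem}

We need two preliminary lemmas. The first will allow us to recognize
the points of a configuration by pairwise tests, which monomials can
perform. Finite groups with retractions onto all subgroups generated by
subsets of the generators are used for a similar purpose in~\cite{ABO}.

\begin{lemma}
\label{cosets}
Let $\cT$ be an alphabet and $G$ a quotient of $\Gamma(\cT)$. Suppose
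that for each $\cS\subset\cT$ there is an endomorphism $\rho_\cS$ of $G$
that fixes the letters in $\cS$ and kills the others. Let $P_i\subset G$
be generated by the letters whose support omits $i$, and $Q_{ij}$ by
those whose support omits $i$ or $j$. If $g_1,\dots,g_d\in G$ satisfy
$g_iQ_{ij}=g_jQ_{ij}$ for all $i\ne j$, then there is $g\in G$ with
$g_iP_i=gP_i$ for all $i$.
\end{lemma}

\begin{proof}
We are free to multiply all $g_i$ on the left by one element, and each
$g_i$ on the right by an element of $P_i$. Let $\cD$ be the family of
$\cS$ such that $\rho_\cS(g_i)=1$ for all $i$. It contains $\emptyset$
and is closed under taking subsets. If $\cT\in\cD$, we are done.
Otherwise we enlarge $\cD$ as follows.

Choose a minimal $\cS\notin\cD$, and put $z_i=\rho_\cS(g_i)$. Then
$\rho_{\cS'}(z_i)=1$ whenever $\cS'\not\supset\cS$. If $\cS$ were the
union of two nonempty sets $\cS_1,\cS_2$, with every support in one
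disjoint from every support in the other, we would have
$z_i=\rho_{\cS_1}(z_i)\rho_{\cS_2}(z_i)=1$ for all $i$. So the supports
of the letters in $\cS$ form a connected hypergraph on their union $K$.
If $i\ne j$ both lie in the support of $a\in\cS$, then $g_i^{-1}g_j$ is
a word not involving $a$, and
$z_i^{-1}z_j=\rho_{\cS-a}(g_i^{-1}g_j)=1$. Hence the $z_i$ with $i\in K$
have a common value $z$. For $i\notin K$, both $z$ and $z_i$ lie in
$P_i$. So we may replace each $g_i$ by $z^{-1}g_iz_i^{-1}z$. The new
elements are killed by $\rho_\cS$, and still by $\rho_{\cS'}$ for all
$\cS'\in\cD$.
\end{proof}

For a finite set $U$, let
$\Lambda_U=\Z[e_u:u\in U]/(e_u^2:u\in U)$, and put
$e_S=\prod_{u\in S}e_u$ for $S\subset U$. Suppose that we are given
finite sets $Y_1,\dots,Y_d$ and elements $z_{i,y}$ of a ring, for
$y\in Y_i$. For $y\in Y_I=\prod_{i\in I}Y_i$, we write
$z_y=\prod_{i\in I}z_{i,y_i}$.

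\begin{lemma}
\label{pruning}
Let the $z_{i,y}\in\Lambda_U$ be monomials, with $z_y\ne0$ for some
$y\in Y_{[d]}$. Then there are elements $z'_{i,y}$ of some
$\Lambda_{U'}$ such that for all $I$ and all $y,y'\in Y_I$:
\begin{enumerate}
\item[(i)] if $z_y=z_{y'}$, then $z'_y=z'_{y'}$;
\item[(ii)] $z'_y\ne0$ if and only if $y$ extends to some
$\tilde y\in Y_{[d]}$ with $z_{\tilde y}\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We modify the elements in $d$ rounds, keeping their coefficients
nonnegative. At any stage, let $F_i$ be the set of monomials occurring
in the $z_{i,y}$. Call a tuple in $\prod_{i\in I}F_i$ {\em alive} if its
product is nonzero. Say that $j$ is {\em good} if each alive tuple
indexed by a set $I$ not containing $j$ extends to an alive tuple
indexed by $I\cup\{j\}$.

In round $j$, call $W\subset U$ {\em bad} if $e_W$ kills every monomial
in $F_j$. Bad sets are nonempty, and supersets of bad sets are bad.
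Adjoin a variable $t_W$ with $t_W^{|W|}=0$ for each bad $W$, and replace
each monomial $e_S$ in $z_{i,y}$ by
\[
 e_S\prod_Wt_W^{|S\cap W|-\delta_{ij}}.
\]
The exponents are nonnegative by the definition of bad. Products indexed
by $I$ are transformed by the same linear rule, with $\delta_{ij}$
replaced by $\sum_{i\in I}\delta_{ij}$. So equalities among them are
preserved. An alive tuple with $j\in I$ stays alive. One with
$j\notin I$ and product $e_S$ stays alive exactly when $S$ is not bad,
that is, when it extends to $j$. Thus $j$ becomes good. An index $i$
that was good remains so: extend a surviving tuple to $j$ if necessary,
and then to $i$ in the old system; the result survives, and so do its
subtuples.

Finish the round by substituting for each $t_W$ a sum of $|W|-1$ new
variables of square zero. This is an injective ring homomorphism. It
replaces $t_W^m$ by a positive multiple of the sum of all products of
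$m$ distinct new variables. An alive tuple of new monomials lies over an
alive tuple of old ones, and any alive extension of the latter lifts,
since enough variables remain unused. So good indices stay good.

After $d$ rounds all indices are good, and we have not changed which
products indexed by $[d]$ vanish. Since the coefficients are
nonnegative, there is no cancellation, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{embedding}]
Let $R$ be the given ring, and present $R\tensor\Q$ with homogeneous
generators $x_i$ of degrees $w_i>0$. The substitution $x_i=y_i^{w_i}$
makes $\Q[y]$ free over $\Q[x]$. So it embeds $R$, preserving degrees,
in a finite-dimensional graded $\Q$-algebra $A$ with $A_0=\Q$ that is
generated by $A_1$. Fix $d\ge1$ and a nonzero $v\in A_d$. We construct a
homomorphism from $A$ to some $\Lambda_U\tensor\Q$ whose kernel is
homogeneous and does not contain $v$.

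Let $B$ consist of a basis of the dual space $A_1^*$ together with its
negatives. Elements of $A_1^{\tensor K}$ are then functions on $B^K$,
odd in each variable. Let $\cT$ consist of bases of the kernels of the
multiplication maps $A_1^{\tensor K}\to A_{|K|}$, for all nonempty
$K\subset[d]$. Lift $v$ to $\tilde v\in A_1^{\tensor d}$, and choose a
linear form on $A_d$ that is nonzero at $v$. Its pullback to
$A_1^{\tensor d}$, expanded in the chosen basis, is an element
$\mu\in\Q[B^d]$ to which Lemma~\ref{configurations} applies. So there is
a configuration $\Omega$ for $([d],\cT)$ with
$\sum_\omega\tilde v(c(\omega))\ne0$. We may assume that $\Omega$ is
the orbit of a point $\omega_0$.

Let $G$ be the quotient of $\Gamma(\cT)$ by the intersection of the
kernels of all its homomorphisms to the symmetric group of $\Omega$.
This group is finite, and every endomorphism of $\Gamma(\cT)$ descends
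to it, so Lemma~\ref{cosets} applies. Put $c(g)=c(\omega_0g)$. Then
$c_i$ is a function on $G/P_i$, the sum of $f_a\circ c$ over each coset
$g\langle a\rangle$ is zero, and $\sum_{g\in G}\tilde v(c(g))\ne0$.

Let $Y_i=G/P_i$ and $U=\coprod_{i<j}G/Q_{ij}$. For $y=gP_i$, put
$z_{i,y}=e_S$, where $S$ consists of the point $gQ_{ij}$ of $G/Q_{ij}$
for each $j>i$, and of all points of $G/Q_{ji}$ except $gQ_{ji}$ for each
$j<i$. The product for $(g_iP_i)_{i\in[d]}$ is nonzero exactly when
$g_iQ_{ij}=g_jQ_{ij}$ for all $i<j$, and it then equals $e_U$. By
Lemma~\ref{cosets}, this happens exactly for the tuples $(gP_i)_i$.

Apply Lemma~\ref{pruning}. For $y\in Y_K$, we get $z'_y\ne0$ exactly
when $y=(gP_i)_{i\in K}$ for some $g$. In that case write $z_K(g)$ and
$z'_K(g)$ for $z_y$ and $z'_y$. The monomial $z_K(g)$ is complementary
to $z_{[d]-K}(g)$. The latter does not change when $g$ is multiplied on
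the right by a letter $a$ with support $K$. Hence $z'_K(ga)=z'_K(g)$ for
such $a$. Also $z'_{[d]}(g)$ is nonzero and independent of $g$.

Define linear maps $\phi_i\colon A_1\to\Lambda_{U'}\tensor\Q$ by
$\phi_i(x)=\sum_{y\in Y_i}x(c_i(y))\,z'_{i,y}$. Their product over
$i\in K$ is the map on $A_1^{\tensor K}$ given by
\[
 f\longmapsto\Bigl|\bigcap_{i\in K}P_i\Bigr|^{-1}
 \sum_{g\in G}f(c(g))\,z'_K(g).
\]
It kills $f_a$ for every letter $a$ with support $K$, as we see by
summing over the cosets $g\langle a\rangle$. So it factors through a map
$\phi_K$ on $A_{|K|}$. Moreover $\phi_{[d]}(v)\ne0$. Adjoin further
variables $\eta_1,\dots,\eta_d$ of square zero. Then
$x\mapsto\sum_i\phi_i(x)\eta_i$ extends to a ring homomorphism $\Phi$ on
$A$, given on $A_m$ for $m\ge1$ by
\[
 \Phi(x)=m!\sum_{|K|=m}\phi_K(x)\prod_{i\in K}\eta_i.
\]
Its kernel is homogeneous, and $\Phi(v)\ne0$.

Since $A$ is finite-dimensional, finitely many such homomorphisms have
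kernels with zero intersection. Write their targets in disjoint sets of
variables, and declare products of variables from different sets to be
zero. This defines a monomial ring $\Lambda$. Adding the homomorphisms
in positive degrees gives an injective homomorphism
$A\to\Lambda\tensor\Q$. Multiply it by $N^m$ in degree $m$, for a
sufficiently divisible positive integer $N$. The result maps $R$ into
$\Lambda$.
\end{proof}

\section{Zerodivisors and nilpotents}
\label{zerodivisors}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{embedding}, it suffices to prove (a). Let
$\Z[x_1,\dots,x_s]/I$ be a monomial ring. Write
$I=I_1\cap\dots\cap I_r$, where each $I_j$ is generated by positive
powers of some (possibly none) of the variables. Carry out the
constructions of Sections~\ref{cyclic} and~\ref{quotients} for this $r$.

By Lemma~\ref{products}, the class in $K_0(\V_k)$ of a product of shape
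$\sigma$ and twist $a$ depends only on $\sigma$ and $a\Sigma_\sigma$.
Denote it by $[\sigma,a]$. We claim that the classes belonging to
distinct pairs $(\sigma,a\Sigma_\sigma)$, including the class $1$ of the
empty product, are linearly independent. The products are \'etale
quotients of abelian varieties, so they have no rational curves. In
characteristic $p$ they are defined over $\F_p$, so $X_\kbar^\perf$ is
the limit of copies of $X_\kbar$ along the $\kbar$-linear Frobenius.
Hence in any characteristic an isomorphism
$X_\kbar^\perf\isom(X'_\kbar)^\perf$ gives a universal homeomorphism
$X_\kbar\to X'_\kbar$. The claim now follows from
Lemmas~\ref{products} and~\ref{independent}, after base change to
$\kbar$.

For $1\le j\le r$, let $\psi_j\colon\Sigma\to\{\pm1\}$ be the Jacobi
symbol modulo $\ell_0\ell_j$. These homomorphisms are distinct, and
$\psi_j(-1)=1$, $\psi_j(w)=-1$. Put
\[
 t_{j,m}=\sum_{a\in\Sigma}\psi_j(a)[T_m(a)],\qquad
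 e_{j,m}=\sum_{a\in\Sigma}\psi_j(a)[S_m(a)].
\]
By orthogonality of the $\psi_j$, a product of these elements vanishes
if two different indices $j$ occur in it. A product of $N\ge1$ of them
with the same $j$ equals
\[
 |\Sigma|^{N-1}\sum_{a\in\Sigma}\psi_j(a)[\sigma,a],
\]
where $\sigma$ is the corresponding shape. This vanishes if some
$e_{j,m}$ is repeated, since then $w\in\Sigma_\sigma$. In all other
cases $\psi_j$ is trivial on $\Sigma_\sigma$, and the claim shows that
these products, together with $1$, are linearly independent. So the
subring generated by the $t_{j,m}$ and $e_{j,m}$ is defined by the
relations $e_{j,m}^2=0$ and the vanishing of products with different
indices $j$.

For each $j$, define an injective homomorphism $\phi_j$ from
$\Z[x_1,\dots,x_s]/I_j$ to this subring as follows. If $x_i^b$ is a
minimal generator of $I_j$, send $x_i$ to a sum of $b-1$ of the
$e_{j,m}$, using disjoint sets of indices $m$ for different $i$.
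If $I_j$ contains no power of $x_i$, send $x_i$ to $t_{j,i}$. The
homomorphism $x_i\mapsto\sum_j\phi_j(x_i)$ takes a polynomial $f$ to
$f(0)+\sum_j(\phi_j(f)-f(0))$. Its kernel is therefore
$\bigcap_jI_j=I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{systems}]
If $g_j$ belongs to the ideal over $\Q$, then a nonzero integer multiple
of it vanishes at every solution. Conversely, suppose that no $g_j$
belongs to the ideal. Enlarge the ideal by all monomials whose weighted
degree exceeds those of all the $g_j$. By homogeneity it still contains
no $g_j$. The image of $\Z[x_1,\dots,x_s]$ in the quotient is a connected
graded ring of finite rank, and Theorem~\ref{main}(b) applies.
\end{proof}

Finally we justify the remark on torsion in Section~\ref{statement}. The
argument is the usual proof that torsion is nilpotent in a ring with a
suitable power operation; compare~\cite[\S4.1]{CSY}.

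\begin{lemma}
\label{torsion}
Let $k$ be perfect, and let $\ell$ be a prime invertible in $k$. If
$x\in K_0(\V_k)$ satisfies $\ell x=0$, then $x^{\ell+1}=0$.
\end{lemma}

\begin{proof}
For quasi-projective $X$, let $P(X)$ be the class of the quotient of
$X^\ell$ by the group of cyclic permutations. Let
$c(x,y)=((x+y)^\ell-x^\ell-y^\ell)/\ell\in\Z[x,y]$. For $Y\subset X$
closed with complement $U$, stratifying $X^\ell$ gives
$P(X)=P(Y)+P(U)+c([Y],[U])$. So $X\mapsto([X],P(X))$ is additive with
values in $K_0(\V_k)^2$, under the abelian group law
$(x,a)+(y,b)=(x+y,a+b+c(x,y))$. Quasi-projective varieties suffice to
present $K_0(\V_k)$, so $P$ extends to a map on $K_0(\V_k)$ with
$P(x+y)=P(x)+P(y)+c(x,y)$. If $\ell x=0$, then
\[
 0=P(\ell x)=\ell P(x)+(\ell^{\ell-1}-1)x^\ell.
\]
Multiplying by $x$ gives $x^{\ell+1}=0$.
\end{proof}

\end{document}
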